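\documentclass[12pt]{article}

\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\G}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\dvec}{\boldsymbol{d}}
\newcommand{\evec}{\boldsymbol{e}}
\newcommand{\xvec}{\boldsymbol{x}}
\newcommand{\yvec}{\boldsymbol{y}}
\newcommand{\zvec}{\boldsymbol{z}}
\newcommand{\Xvec}{\boldsymbol{X}}
\newcommand{\Yvec}{\boldsymbol{Y}}
\newcommand{\one}{\boldsymbol{1}}
\newcommand{\ind}[1]{1_{\{#1\}}}
\newcommand{\E}{\operatorname{\mathbb{E}}}
\renewcommand{\Pr}{\operatorname{\mathbb{P}}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title{A short proof of Kim--Vu's sandwich conjecture}
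\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The sandwich conjecture of Kim and Vu says that, for $d\gg\log n$, the random $d$-regular graph can be placed with high probability between two binomial random graphs of density $(1+o(1))d/n$. Gao, Isaev and McKay proved it for $\min\{d,n-d\}\gg\log^4 n$, and Behague, Il'kovi\v{c} and Montgomery proved it in full. We give a short elementary proof that produces both sides of the sandwich at once. The proof also covers all near-regular degree sequences with $d\gg\log n$.
\end{abstract}

\section{Introduction}

Let $\G(n,p)$ be the binomial random graph on $[n]=\{1,\ldots,n\}$ with edge probability $p$. Let $\G(n,d)$ be a uniformly random $d$-regular graph on $[n]$ and, more generally, let $\G(n,\dvec)$ be a uniformly random graph with degree sequence $\dvec=(d_1,\ldots,d_n)$. The first model has independent edges and is much easier to study than the other two. In 2004, Kim and Vu~\cite{KV} proposed a general way to carry results about monotone properties from $\G(n,p)$ over to $\G(n,d)$.

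\begin{conjecture}[Sandwich conjecture]\label{con:regular}
If $d\gg\log n$, then for some $p_*,p^*=(1+o(1))d/n$ one can couple $G_*\sim\G(n,p_*)$, $G\sim\G(n,d)$ and $G^*\sim\G(n,p^*)$ so that $G_*\subseteq G\subseteq G^*$ with probability $1-o(1)$.
\end{conjecture}

Kim and Vu obtained the bottom inclusion $G_*\subseteq G$ for $\log n\ll d\ll n^{1/3}/\log^2n$, and Dudek, Frieze, Ruci\'nski and \v{S}ileikis~\cite{DFRS} obtained it for $\log n\ll d\ll n$. The top inclusion took longer. Gao, Isaev and McKay~\cite{GIMdense} established both inclusions for $\min\{d,n-d\}\gg n/\sqrt{\log n}$. This bound was lowered to $(n\log n)^{3/4}$ by Klimo\v{s}ov\'a, Reiher, Ruci\'nski and \v{S}ileikis~\cite{KRRS}, and then to $\log^4n$ by Gao, Isaev and McKay~\cite{GIM}. The whole conjecture was proved by Behague, Il'kovi\v{c} and Montgomery~\cite{BIM}. At about the same time, Gao, Isaev and P\'erez-Gim\'enez~\cite{GIP} settled the case $n-d=O(\log^4n)$, and obtained $p^*=(8+o(1))d/n$ for $\log n\ll d=O(\log^4 n)$.

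The purpose of this paper is to give a short proof of the theorem of~\cite{BIM}, and hence of the main theorem of~\cite{GIM}.

\begin{theorem}\label{thm:regular}
Conjecture~\ref{con:regular} is true.
\end{theorem}

Our argument does not need the degrees to be exactly equal. The following notion and conjecture are due to Gao, Isaev and McKay; see~\cite{GIMdense,GIM}.

\begin{definition}
Let $d=d(n)\in(0,n)$. A degree sequence $\dvec=\dvec(n)$ is near $d$-regular if $\max_v|d_v-d|=o(\min\{d,n-d\})$.
\end{definition}

\begin{conjecture}\label{con:near}
Conjecture~\ref{con:regular} remains true when $\G(n,d)$ is replaced by $\G(n,\dvec)$, for any near $d$-regular degree sequence $\dvec$.
\end{conjecture}

This was proved in~\cite{GIMdense} for $\min\{d,n-d\}=\Theta(n)$. It was proved in~\cite{GIM} for $\min\{d,n-d\}\gg\log^4n$, provided that the degrees differ by $o(\min\{d,n-d\}/\log n)$. The paper~\cite{BIM} treats regular graphs only, and as far as we know the next result is new in this generality.

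\begin{theorem}\label{thm:near}
Conjecture~\ref{con:near} is true.
\end{theorem}

Theorem~\ref{thm:regular} is a special case. Except when $d$ is very close to $n$, Theorem~\ref{thm:near} follows directly from a quantitative statement.

\begin{theorem}\label{thm:quant}
There is an absolute constant $\xi_0>0$ with the following property. Suppose that $0<\xi\leq\xi_0$ and
\begin{equation}\label{eq:assume}
 \xi^{-3}\log n\leq d\leq n/2,\qquad \max_v|d_v-d|\leq\xi d.
\end{equation}
Then, for some $p_*,p^*=(1+O(\xi))d/n$, one can couple $G_*\sim\G(n,p_*)$, $G\sim\G(n,\dvec)$ and $G^*\sim\G(n,p^*)$ so that $\Pr(G_*\subseteq G\subseteq G^*)\geq1-8n^{-2}$.
\end{theorem}

We always assume that $n$ is large and that some graph has degree sequence $\dvec$. Graphs are simple, have vertex set $[n]$, and are identified with their edge sets. A \emph{non-neighbour} of $u$ is a vertex other than $u$ that is not adjacent to $u$. We write $f\ll g$ for $f=o(g)$. The constants in $O(\cdot)$ and $\Omega(\cdot)$ are absolute, and a vector is $O(f)$ if each of its components is. The standard basis vectors of $\mathbb{R}^n$ are $\evec_1,\ldots,\evec_n$, and $\one$ and $J$ are the all-ones vector and matrix.

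\subsection{Proof ideas}

The proofs in~\cite{GIM,BIM} generate $G$ one edge or non-edge at a time. They must show that, given what has been exposed, the undecided pairs are almost equally likely to be edges. For the top inclusion this is a question about a uniformly random factor of a graph that may be sparse. Both papers answer it by accurately counting switchings of unbounded length, using spectral estimates in~\cite{GIM} and concentration of path counts in~\cite{BIM}.

We do not estimate any such probability. Instead we start from a sample of $\G(n,\dvec)$ and overwrite it, using a random walk that alternately adds an edge and deletes an edge. There are three steps.
\begin{enumerate}
\item When the walk returns to its starting point for the $k$th time, the graph is again distributed exactly as $\G(n,\dvec)$. This is seen by reversing the walk.
\item By that time every vertex has made about $k$ additions and about $k$ deletions, whatever the initial graph was. The reason is that these counts nearly satisfy a linear system, whose solutions are nearly constant because the square of a symmetric matrix is positive semidefinite.
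\item Each vertex reads its choices from its own Poisson processes, and by step 2 we know in advance roughly how far it will read. The effect of the walk is therefore squeezed between two updates that treat all pairs independently. Repeating these updates from the empty and the complete graph gives $G_*$ and $G^*$.
\end{enumerate}
No enumeration formula or pseudorandomness property is needed. The only tools we quote are the basic properties of Poisson processes and the maximal inequality for nonnegative supermartingales.

Several ingredients are familiar from other settings. Markov chains that pass through graphs with two degree defects go back to Jerrum and Sinclair~\cite{JS}, and moving one defect until it cancels the other is the idea of worm algorithms~\cite{PS}. The closed walk can be viewed as a long random version of the alternating switchings in~\cite{GIM}. Comparing two measures by coupling chains that preserve them is Holley's method~\cite{Holley}, and enclosing a chain between two others started from the extreme states is standard in perfect sampling~\cite{PW,Huber}. Driving a walk by randomness stored at the vertices is in the spirit of Rubin's construction (see~\cite{Davis}) and Wilson's stacks~\cite{Wilson}. Poisson sampling is also used in~\cite{GIMdense,GIM} to obtain exactly binomial graphs, and the condition $d\gg\xi^{-3}\log n$ already appears in~\cite{GIM}.

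\section{Sandwich}

We define the walk in Section~\ref{s:round} and compare it with independent updates in Section~\ref{s:clocks}. The theorems are proved in Sections~\ref{s:both} and~\ref{s:near}. They rely on two estimates, Lemmas~\ref{l:balance} and~\ref{l:small}, whose proofs are in Section~\ref{s:walks}. The second estimate is used only when $n-d<\log^2n$, so it is not needed for the results of~\cite{GIM}.

\subsection{A walk that preserves the uniform distribution}\label{s:round}

Let $\dvec$ be a degree sequence with $\max_v d_v\leq n-2$. Fix a vertex $r$, called the \emph{root}, and an integer $k\geq1$. Given a graph $G$ with degree sequence $\dvec$, put $u_0=r$. Step $t=1,2,\ldots$ consists of two moves, each applied to the current graph.
\begin{itemize}
\item \emph{Addition.} Choose a uniformly random non-neighbour $v_t$ of $u_{t-1}$, and add $u_{t-1}v_t$.
\item \emph{Deletion.} Choose a uniformly random neighbour $u_t$ of $v_t$, and delete $v_tu_t$. The choice $u_t=u_{t-1}$ is allowed.
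\end{itemize}
By induction, the degree sequence is $\dvec+\evec_r+\evec_{v_t}$ after the addition and $\dvec+\evec_r-\evec_{u_t}$ after the deletion. Hence, if $u_{t-1}=u$ and $v_t=v$, the numbers of choices in the two moves are the positive integers
\begin{equation}\label{eq:ab}
 a(u):=n-d_u-\ind{u=r}\qquad\text{and}\qquad b(v):=d_v+1+\ind{v=r}.
\end{equation}
They do not depend on the current graph.

Let $\tau$ be the $k$th index $t\geq1$ with $u_t=r$. Steps $1,\ldots,\tau$ form a \emph{round}, and its \emph{output} $G'$ is the graph after step $\tau$. If there is no such index, put $\tau=\infty$ and $G'=G$. In either case $G'$ has degree sequence $\dvec$.

\begin{lemma}\label{l:uniform}
If $G\sim\G(n,\dvec)$, then $G'\sim\G(n,\dvec)$.
\end{lemma}

\begin{proof}
Let $H\neq H'$ be graphs with degree sequence $\dvec$, and let $u_0,v_1,u_1,\ldots,v_\tau,u_\tau$ be a round leading from $H$ to $H'$. Its probability is
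\[
 \prod_{t=1}^{\tau}\frac{1}{a(u_{t-1})\,b(v_t)}.
\]
Started from $H'$, the reversed sequence adds $u_\tau v_\tau$, deletes $v_\tau u_{\tau-1}$, and so on, undoing the moves one by one. Since $u_0=u_\tau=r$, it also makes its $k$th return to $r$ at step $\tau$, and it has the same probability. Reversal is thus a probability-preserving bijection between the rounds from $H$ to $H'$ and those from $H'$ to $H$. So the transition matrix is symmetric, and therefore preserves the uniform distribution.
\end{proof}

\subsection{Poisson clocks}\label{s:clocks}

We now specify how the random choices are made. For every ordered pair $(u,v)$ of distinct vertices, take two Poisson processes $\cA_{uv},\cD_{uv}\subset(0,\infty)$ of rate $1$. All of them are independent of each other and of $G$. Each vertex has an \emph{addition clock} and a \emph{deletion clock}, which start at $0$ and move only as follows.
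\begin{itemize}
\item For an addition from $u$, advance the addition clock of $u$ to the next point that lies in $\cA_{uv}$ for some current non-neighbour $v$ of $u$, and add $uv$.
\item For a deletion from $v$, advance the deletion clock of $v$ to the next point that lies in $\cD_{vu}$ for some current neighbour $u$ of $v$, and delete $vu$.
\end{itemize}
By the strong Markov property, conditionally on the history before any move, the unread parts of the processes are again independent Poisson processes of rate $1$. Each choice is therefore uniform, as required, and the clock advances by an exponential variable of rate $a(u)$ or $b(v)$, respectively.

If $\tau<\infty$, let $\alpha_w$ and $\beta_w$ be the readings of the addition and deletion clocks of $w$ at the end of the round. Let $\cA(s)$ be the graph of all pairs $uv$ for which $\cA_{uv}\cup\cA_{vu}$ meets $(0,s]$, and define $\cD(s)$ in the same way. For fixed $s$, both graphs are distributed as $\G(n,1-e^{-2s})$.

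\begin{lemma}\label{l:squeeze}
If $\tau<\infty$, and $\alpha_w\in[\alpha^-,\alpha^+]$ and $\beta_w\in[\beta^-,\beta^+]$ for all $w$, then
\begin{equation}\label{eq:squeeze}
 \bigl(G\cup\cA(\alpha^-)\bigr)\setminus\cD(\beta^+)\ \subseteq\ G'\ \subseteq\ \bigl(G\setminus\cD(\beta^-)\bigr)\cup\cA(\alpha^+).
\end{equation}
\end{lemma}

\begin{proof}
When the addition clock of $u$ reaches a point of $\cA_{uv}$, either $uv$ is already an edge or it is added. So every pair in $G\cup\cA(\alpha^-)$ is an edge at some moment of the round. Only pairs in $\cD(\beta^+)$ are deleted during the round, and the first inclusion follows. Likewise, every pair outside $G\setminus\cD(\beta^-)$ is a non-edge at some moment, and only pairs in $\cA(\alpha^+)$ are added. This gives the second inclusion.
\end{proof}

The next lemma, proved in Section~\ref{s:balance}, says that the final readings are almost deterministic.

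\begin{lemma}\label{l:balance}
Assume \eqref{eq:assume} with $\xi$ sufficiently small, and let $k=\lceil\xi d\rceil$. For every root and every initial graph $G$ with degree sequence $\dvec$, with probability at least $1-8n^{-3}$ we have $\tau<\infty$ and
\[
 \alpha_w=(1+O(\xi))\frac{k}{n-d},\qquad \beta_w=(1+O(\xi))\frac kd\qquad\text{for all }w\in[n].
\]
\end{lemma}

\subsection{Bottom and top of the sandwich}\label{s:both}

\begin{proof}[Proof of Theorem~\ref{thm:quant}]
Let $k=\lceil\xi d\rceil$. By Lemmas~\ref{l:squeeze} and~\ref{l:balance}, there are deterministic numbers
\[
 \alpha^\pm=(1+O(\xi))\frac k{n-d},\qquad \beta^\pm=(1+O(\xi))\frac kd
\]
such that, for every initial graph, \eqref{eq:squeeze} holds with probability at least $1-8n^{-3}$. All four numbers are $O(\xi)$.

Take $G_0\sim\G(n,\dvec)$ and perform $n$ rounds in succession, with outputs $G_1,\ldots,G_n$. In each round the clocks restart from $0$ and new independent Poisson processes are used; those of round $i$ define the graphs $\cA_i(s)$ and $\cD_i(s)$. By Lemma~\ref{l:uniform}, $G_n\sim\G(n,\dvec)$. Put $L_0=\emptyset$, $U_0=K_n$ and
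\[
 L_i=\bigl(L_{i-1}\cup\cA_i(\alpha^-)\bigr)\setminus\cD_i(\beta^+),\qquad
 U_i=\bigl(U_{i-1}\setminus\cD_i(\beta^-)\bigr)\cup\cA_i(\alpha^+).
\]
With probability at least $1-8n^{-2}$, \eqref{eq:squeeze} holds in every round. Both bounds in \eqref{eq:squeeze} are increasing in $G$, so induction then gives $L_n\subseteq G_n\subseteq U_n$.

It remains to find the unconditional distributions of $L_n$ and $U_n$. In the sequence $(L_i)$, the state of a pair depends only on the Poisson processes of that pair. So the pairs follow independent copies of a two-state Markov chain, and $L_n\sim\G(n,p_*)$ for some $p_*$. In this chain an absent pair appears with probability $q$ and a present pair disappears with probability $q'$, where
\[
 q=(1-e^{-2\alpha^-})e^{-2\beta^+}=(1+O(\xi))\frac{2k}{n-d},\qquad
 q'=1-e^{-2\beta^+}=(1+O(\xi))\frac{2k}{d}.
\]
The stationary probability of being present is $q/(q+q')=(1+O(\xi))d/n$. Since $\xi\leq q+q'\leq1$, it differs from $p_*$ by at most
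\[
 (1-q-q')^n\leq e^{-\xi n}\leq 1/n\leq\xi d/n,
\]
where we used \eqref{eq:assume}. Thus $p_*=(1+O(\xi))d/n$. For $(U_i)$, the two transition probabilities are $1-e^{-2\alpha^+}$ and $(1-e^{-2\beta^-})e^{-2\alpha^+}$. They satisfy the same estimates, so $U_n\sim\G(n,p^*)$ with $p^*=(1+O(\xi))d/n$. The required coupling is $(L_n,G_n,U_n)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:near}}\label{s:near}

If $d\leq n/2$, apply Theorem~\ref{thm:quant} with
\[
 \xi=\max\Bigl\{(\log n/d)^{1/3},\ \max_v|d_v-d|/d\Bigr\}=o(1).
\]
For larger $d$, we pass to the complementary sequence $\dvec'$ given by $d'_v=n-1-d_v$. If $\log^2n\leq n-d<n/2$, then $\dvec'$ is near $(n-d)$-regular, so the first case gives a sandwich for $\G(n,\dvec')$. The complements of its three graphs form a sandwich for $\G(n,\dvec)$, with edge probabilities $1-(1+o(1))(n-d)/n=(1+o(1))d/n$.

When $n-d<\log^2n$, we can take $G^*=K_n$, and it suffices to embed $\G(n,\dvec')$ in a binomial random graph of density $o(1)$. For this we use a crude substitute for Lemma~\ref{l:balance}, proved in Section~\ref{s:small}.

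\begin{lemma}\label{l:small}
Suppose that all degrees of the initial graph lie in $[1,2\log^2n]$. Let the root have maximum degree, and let $k=\lceil\log^6n\rceil$. Then, with probability at least $1-8n^{-3}$, we have $\tau<\infty$, and $\alpha_w\leq n^{-1/2}$ and $\beta_w\geq2\log n$ for all $w$.
\end{lemma}

The positive integers $d'_v+1$ are all $(1+o(1))(n-d)$. So either all $d'_v$ are zero, and there is nothing to prove, or they all lie in $[1,2\log^2n]$. In the latter case, run one round as in Lemma~\ref{l:small} from a sample of $\G(n,\dvec')$. Its output $G'$ is distributed as $\G(n,\dvec')$. A union bound shows that $\cD(2\log n)=K_n$ with probability at least $1-n^{-2}$. Hence, by the second inclusion in \eqref{eq:squeeze}, $G'\subseteq\cA(n^{-1/2})$ with probability $1-o(1)$. The graph $\cA(n^{-1/2})$ is binomial with density $o(1)$, as required.\qed

\section{Alternating walks}\label{s:walks}

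It remains to prove Lemmas~\ref{l:balance} and~\ref{l:small}. We will apply the concentration bound of Lemma~\ref{l:conc} to four sequences for each vertex $w$:
\begin{equation}\label{eq:sequences}
 \ind{u_t=w},\qquad \ind{v_t=w},\qquad a(w)\alpha_{w,t},\qquad b(w)\beta_{w,t}\qquad(t\geq1).
\end{equation}
Here $\alpha_{w,t}$ and $\beta_{w,t}$ are the amounts by which the two clocks of $w$ advance in step $t$. Unless stated otherwise, each term is conditioned on the history before the move that determines it. A term of the third or fourth sequence is then exponential with mean $1$ if the clock in question is used, and zero otherwise. Let $X_w(t)$ and $Y_w(t)$ be the sums of the first $t$ terms of the first and second sequences.

\subsection{Proof of Lemma~\ref{l:balance}}\label{s:balance}

By \eqref{eq:assume} and \eqref{eq:ab},
\begin{equation}\label{eq:sizes}
 \xi^{-2}\log n\leq k\leq2\xi d,\qquad a(w)=(1+O(\xi))(n-d),\qquad b(w)=(1+O(\xi))d.
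\end{equation}
Let $T$ be the first $t$ such that $t=\tau$ or one of the counts $X_w(t)$, $Y_w(t)$ reaches $2k$. Write $X_w=X_w(T)$ and $Y_w=Y_w(T)$, and let $\Xvec$ and $\Yvec$ be the corresponding vectors. Their components are at most $2k$, and $T=\sum_wX_w\leq2kn$.

With probability at least $1-8n^{-3}$, the conclusion of Lemma~\ref{l:conc} with $\lambda=\xi$ holds for all $4n$ sequences \eqref{eq:sequences}. We work on this event from now on. For each sequence, the sum $S_T$ of the first $T$ terms and the sum $Q_T$ of their conditional means satisfy $|S_T-Q_T|\leq\xi Q_T+4\xi k$. We have $S_T\leq2k$ for the first two sequences and $Q_T\leq2k+1$ for the last two. So in all cases
\begin{equation}\label{eq:SQ}
 S_T=Q_T+O(\xi k).
\end{equation}

\medskip\noindent\emph{A linear system for the counts.}
Let $M$ be the adjacency matrix of the initial graph $G$, and fix a vertex $w$. Call a vertex $z$ \emph{exceptional} if $z=w$ or the pair $zw$ is added or deleted in the first $T$ steps. Every vertex occurs at most $4k+1$ times in the walk $u_0,v_1,u_1,\ldots,v_T,u_T$. Hence there are $O(k)$ exceptional vertices, and $O(k^2)$ steps $t\leq T$ in which $u_{t-1}$ or $v_t$ is exceptional. In every other step $t\leq T$, the conditional probabilities of $v_t=w$ and of $u_t=w$ are, respectively,
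\[
 \frac{1-M_{wu_{t-1}}}{a(u_{t-1})}\qquad\text{and}\qquad\frac{M_{wv_t}}{b(v_t)}.
\]
In each of the remaining steps these expressions are wrong by $O(1/d)$, which gives a total error of $O(k^2/d)=O(\xi k)$. Replacing $u_0,\ldots,u_{T-1}$ by $u_1,\ldots,u_T$ in the sum of the first expression costs a further $O(1/d)$. Therefore, by \eqref{eq:SQ},
\[
 Y_w=\sum_{u}\frac{(1-M_{wu})X_u}{a(u)}+O(\xi k),\qquad X_w=\sum_v\frac{M_{wv}Y_v}{b(v)}+O(\xi k).
\]
Both sums have nonnegative terms and are $O(k)$, so \eqref{eq:sizes} gives
\[
 \Yvec=\frac{(J-M)\Xvec}{n-d}+O(\xi k),\qquad \Xvec=\frac{M\Yvec}{d}+O(\xi k).
\]
Put $m=T/n\leq2k$, $\xvec=\Xvec-m\one$ and $\yvec=\Yvec-m\one$. The row sums of $(J-M)/(n-d)$ and of $M/d$ are $1+O(\xi)$, and $J\xvec=\boldsymbol{0}$. Hence
\begin{equation}\label{eq:system}
 \yvec=-\frac{M\xvec}{n-d}+O(\xi k),\qquad \xvec=\frac{M\yvec}{d}+O(\xi k).
\end{equation}

\medskip\noindent\emph{Solving the system.}
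Substitute the first equation into the second. Since the row sums of $M/d$ are at most $2$, we obtain
\[
 \zvec:=\xvec+\frac{M^2\xvec}{d(n-d)}=O(\xi k).
\]
As $M$ is symmetric, $\xvec^{\mathsf T}M^2\xvec\geq0$, and so $\norm{\xvec}_2^2\leq\xvec^{\mathsf T}\zvec\leq\norm{\xvec}_2\norm{\zvec}_2$. The entries of $M$ are $0$ or $1$, so
\[
 \norm{M\xvec}_\infty\leq\norm{\xvec}_1\leq\sqrt n\,\norm{\xvec}_2\leq\sqrt n\,\norm{\zvec}_2=O(\xi kn).
\]
Since $n-d\geq n/2$, the first equation in \eqref{eq:system} now gives $\yvec=O(\xi k)$, and then the second gives $\xvec=O(\xi k)$.

Thus all the counts $X_w$ and $Y_w$ are within $O(\xi k)$ of one another. One of them is $X_r\leq k$, so for small $\xi$ none has reached $2k$. By the definition of $T$, this means that $T=\tau$ and $X_r=k$. Hence every count is $(1+O(\xi))k$. Because $u_0=u_\tau$, the addition clock of $w$ was used exactly $X_w$ times, and its deletion clock was used $Y_w$ times. Applying \eqref{eq:SQ} to the last two sequences in \eqref{eq:sequences}, we get
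\[
 a(w)\alpha_w=(1+O(\xi))k,\qquad b(w)\beta_w=(1+O(\xi))k.
\]
The lemma follows from \eqref{eq:sizes}.\qed

\subsection{Proof of Lemma~\ref{l:small}}\label{s:small}

Let $B=d_r+2=O(\log^2n)$. Throughout the walk all degrees are at most $B$, and for every $w$ we have $n/2\leq a(w)\leq n$ and $2\leq b(w)\leq B$. In this proof we condition $\ind{u_t=w}$ on the history $\cF_{t-1}$ before the whole of step $t$. We claim that
\begin{equation}\label{eq:crude}
 \Pr(u_t=w\mid\cF_{t-1})\leq\frac{2B}{n}+\frac12\ind{u_{t-1}=w},\qquad \Pr(u_t=r\mid\cF_{t-1})\geq\frac1{nB}.
\end{equation}
Indeed, the event $u_t=u_{t-1}$ has conditional probability between $1/B$ and $1/2$. If $w\neq u_{t-1}$, then $u_t=w$ requires $v_t$ to be one of the at most $B$ current neighbours of $w$. If $r\neq u_{t-1}$, then $r$ has $d_r+1$ neighbours and $u_{t-1}$ has at most $d_r-1$, so some neighbour of $r$ is a possible choice for $v_t$. These three observations prove \eqref{eq:crude}.

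By Lemma~\ref{l:conc} with $\lambda=1/2$, with probability at least $1-8n^{-3}$ all the sequences \eqref{eq:sequences} satisfy
\begin{equation}\label{eq:half}
 \tfrac12Q_t-8\log n\leq S_t\leq\tfrac32Q_t+8\log n\qquad\text{for all }t.
\end{equation}
On this event, \eqref{eq:crude} gives
\[
 X_r(t)\geq\frac{t}{2nB}-8\log n,\qquad X_w(t)\leq\frac{3Bt}{n}+\frac34\bigl(X_w(t)+1\bigr)+8\log n.
\]
The first inequality shows that $\tau=O(nBk)$. The second shows that $X_w(t)=O(Bt/n+\log n)$. It follows that $X_w(\tau)=O(B^2k)$ for all $w$ and, since $X_r(\tau)=k$, that $\tau=\Omega(nk/B)$.

The conditional probability of $v_t=w$ is at most $2/n$, so $Y_w(\tau)=O(Bk)$. Every vertex therefore occurs $O(B^2k)$ times in the round, and only $O(B^2k)$ vertices are ever adjacent to a given vertex $w$ during it. Hence $w$ is a non-neighbour of $u_{t-1}$ in all but $O(B^4k^2)=o(\tau)$ steps, and in each such step $v_t=w$ has conditional probability at least $1/n$. By \eqref{eq:half}, $Y_w(\tau)=\Omega(k/B)$. Finally, applying \eqref{eq:half} to the clocks gives
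\[
 \alpha_w=O(B^2k/n)=o(n^{-1/2}),\qquad \beta_w=\Omega(k/B^2)=\Omega(\log^2n),
\]
which proves the lemma.\qed

\section{Appendix}

We include a proof of the standard martingale bound used in Section~\ref{s:walks}.

\begin{lemma}\label{l:conc}
Let $(Z_t)_{t\geq1}$ be adapted to a filtration $(\cF_t)_{t\geq0}$. Suppose that, conditionally on $\cF_{t-1}$, the variable $Z_t$ either takes values in $\{0,1\}$ or is exponential with mean $1$. Put
\[
 S_t=\sum_{s\leq t}Z_s,\qquad Q_t=\sum_{s\leq t}\E(Z_s\mid\cF_{s-1}).
\]
If $0<\lambda\leq1/2$, then with probability at least $1-2n^{-4}$,
\[
 |S_t-Q_t|\leq\lambda Q_t+4\lambda^{-1}\log n\qquad\text{for all }t.
\]
\end{lemma}

\begin{proof}
Let $\theta=\pm\lambda$ and $q=\E(Z_t\mid\cF_{t-1})$. Then $\E(e^{\theta Z_t}\mid\cF_{t-1})$ equals $1+q(e^\theta-1)$ in the first case, and equals $1/(1-\theta)$ in the second, where $q=1$. For $|\theta|\leq1/2$, both $e^\theta-1$ and $-\log(1-\theta)$ are at most $\theta+\theta^2$. So in either case the conditional expectation is at most $\exp((\theta+\lambda^2)q)$. Hence $\exp\bigl(\theta(S_t-Q_t)-\lambda^2Q_t\bigr)$ is a nonnegative supermartingale starting at $1$. By the maximal inequality, the probability that it ever exceeds $n^4$ is at most $n^{-4}$. Taking both signs of $\theta$ proves the lemma.
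\end{proof}

\end{document}
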